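# On the Four-Dimensional Hierarchical Diluted Ising Model

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study the site-diluted Ising model on a four-dimensional hierarchical lattice. For every spin concentration $0<p<1$ and sufficiently large elementary cells, we prove that the quenched susceptibility diverges as $t^{-1}\exp[(A+o(1))\sqrt{|\log t|}]$, with an explicit constant $A$ independent of $p$. The mean field law therefore fails by more than any power of a logarithm, although the critical fixed point is Gaussian. In $4-\epsilon$ dimensions we prove that $\gamma=1+\frac12A\sqrt\epsilon+O(\epsilon^{3/5})$.

# 1 Introduction

The Harris criterion [2] does not decide how dilution affects the four-dimensional Ising model, whose specific heat exponent vanishes. Parisi and Ruiz-Lorenzo [1] simulated this case. At concentration $p=0.8$ their data were compatible with the logarithmic corrections of the pure model. At $p=0.3$ they measured $\gamma\approx1.45$ and proposed a new, non-Gaussian fixed point.

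Later simulations and series expansions [5, 6, 7] favor the earlier prediction of Aharony [4]. In his picture the fixed point is Gaussian but, up to a power of $|\log t|$,

$$\chi\sim t^{-1}\exp\sqrt{\tfrac6{53}|\log t|}. \tag{1}$$

In $4-\epsilon$ dimensions the same calculation gives Khmelnitskii's result [3],

$$\gamma\simeq1+\tfrac12\sqrt{\tfrac6{53}\epsilon}. \tag{2}$$

Both formulas come from formal perturbation theory for replicas. To our knowledge, neither law has been proved for any spin model. The bound $\nu\ge2/d$ of [8] only gives the mean field value in four dimensions. The rigorous results for the nearest neighbor model [9] and for hierarchical models [11–14] concern pure systems.

There are two obstacles to a proof. The one-loop flow is degenerate, so the stability of the Gaussian fixed point is decided at two loops. Moreover, at every scale some rare regions are already ordered, and no expansion holds inside them. The second difficulty is the one that motivated [1].

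In this paper we prove laws of the form (1) and (2), with exact constants, for a diluted version of Dyson's hierarchical model [10]. The statements are Theorems 1 and 2 in Sections 8 and 9. The concentration is arbitrary and no assumption is made on the rare regions. We do require large elementary cells, so that the flow starts at weak coupling. We prove nothing about the nearest neighbor model on $\mathbb Z^4$.

The use of the Lee–Yang theorem to control a hierarchical flow of cumulants comes from Hara, Hattori and Watanabe [13], and relies on Newman's inequalities [15]. Our flow equation is a zero-dimensional Wetterich equation [16], expanded in disorder cumulants as in [17]. Following rare regions through a rigorous renormalization group goes back to [18]. The main new ingredients are Lemma 2, which controls these regions by a single inequality, and the estimate of the temperature derivative in Section 6.

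# 2 The Model.

Fix integers $L\ge2$ and $r\ge1$, and put $B=L^4$ and $V=r^4$. Tile $\mathbb N^4$ by cubes of side $rL^n$, the *blocks of level $n$*. A block of level $n+1$ consists of $B$ blocks of level $n$, its *children*.

Each site carries a spin $\sigma_x=\pm1$ and an independent quenched variable $\xi_x$, equal to $1$ with probability $p$ and to $0$ otherwise. The magnetization of a block $\mathfrak b$ is $M_{\mathfrak b}=\sum_{x\in\mathfrak b}\xi_x\sigma_x$. The Hamiltonian of a block of level $N$ is

$$\mathcal H=-\frac{\ell-1}{2V}\sum_{n=1}^N(B\ell)^{-n}\sum_{\mathfrak b\text{ of level }n}M_{\mathfrak b}^2,\qquad \ell=B^{2/(4-\epsilon)}. \tag{3}$$

For $\epsilon=0$ we have $\ell=L^2$, and the couplings are those of the four-dimensional hierarchical Laplacian. For $\epsilon>0$ the spectral dimension is $4-\epsilon$.

We write $\langle\cdot\rangle$ for the thermal average with weight $e^{-\beta\mathcal H}$, and $\mathbb E,\mathbb P$ for the disorder. The quenched susceptibility is

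$$\chi(\beta)=\lim_{N\to\infty}\frac{\mathbb E\langle M^2\rangle}{VB^N}.$$

By the Griffiths inequalities the ratio increases with $N$ and with $\beta$. We put $\beta_c=\sup\{\beta:\chi(\beta)<\infty\}$ and $t=\beta_c/\beta-1$. We shall also need

$$\lambda=\log\frac{\ell^2}B=\frac{4\epsilon\log L}{4-\epsilon},\qquad \tau=1-\ell^{-2},\qquad \omega=1+4\ell^{-1}+\ell^{-2}.$$

Throughout, $V$ is large and $0\le\lambda\le1/(2V^2)$. Unless stated otherwise, constants depend only on $L$, $p$ and the order of the moment or cumulant considered.

# 3 Method and Observables.

## 3.1 Block spins

For an isolated block of level $n$ let

$$S=\sqrt{\beta/V}\,(B\ell)^{-n/2}M,\qquad W(h)=\log\langle e^{hS}\rangle,\qquad m=W'.$$

Denote the thermal cumulants of $S$ by $\kappa_{2j}$, and put $a=\kappa_2$, $b=-\kappa_4$, $c=\kappa_6$. These quantities depend on the disorder, and $\chi=\lim_n\ell^n\,\mathbb Ea_n/\beta$.

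The Lee–Yang theorem gives $W(h)=\sum_j\log(1+h^2/\alpha_j^2)$ with real $\alpha_j$ [15]. It follows that $(-1)^{j-1}\kappa_{2j}\ge0$, that $|\kappa_{2j}|\le C_jb^{j/2}$ for $j\ge2$, and that $m(h)/h$ decreases for $h>0$, with

$$a-\tfrac16bh^2\le m(h)/h\le a-\tfrac16bh^2+\tfrac1{120}ch^4. \tag{4}$$

Jensen's inequality gives $b\le2a^2$. Taking $h=\sqrt{a-\theta}/a$ in (4), we find

$$m(h)\le\theta h+z\ \text{ for all }h\ge0\quad\Longrightarrow\quad\max(a-\theta,0)^{3/2}\le2az. \tag{5}$$

One renormalization step has two parts. First form $T=(B\ell)^{-1/2}\sum_{i=1}^BS_i$ from independent children. Then tilt its law by $e^{sT^2/2}$, with $s$ increasing from $0$ to $\ell-1$. The result is the spin of the parent.

We mark the parent by the subscript $+$, averages over the children by a bar, and intermediate values by the argument $s$. Thus

$$a(0)=\bar a/\ell,\qquad b(0)=\bar b/(B\ell^2),\qquad c(0)=\bar c/(B^2\ell^3).$$

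During the tilt,

$$\partial_sW=\tfrac12\left(W''+W'^2-a\right), \tag{6}$$

$$\partial_sa=a^2-\tfrac12b,\qquad\partial_sb=4ab-\tfrac12c,\qquad\partial_sc=6ac+10b^2+\tfrac12\kappa_8. \tag{7}$$

In particular $a(s)$ increases with $s$.

**Lemma 1.** *(a) If $0<a(0)<1/s$ and $G=(1-sa(0))^{-1}$, then*

$$b(s)\le b(0)G^4,\qquad 0\le a(0)G-a(s)\le\frac{b(0)G^3}{2a(0)}.$$

*(b) Suppose that $m_i(h)\le\theta_ih+z_i$ for $h\ge0$, with $z_i\ge0$ and $(\ell-1)\bar\theta<\ell$. Then, for $h\ge0$,*

$$m_+(h)\le\frac{\bar\theta h+(\ell/B)^{1/2}\sum_iz_i}{\ell-(\ell-1)\bar\theta}.$$

*Proof.* (a) Let $\hat a=a(0)G$, so that $\partial_s\hat a=\hat a^2$. By (7), $a\le\hat a$ and $\partial_sb\le4\hat ab$, which gives the bound on $b$. Also $\partial_s[(\hat a-a)/\hat a^2]\le b/(2\hat a^2)$. Integrating gives the remaining bound.

(b) Let $W_T$ and $m_T$ refer to the untilted variable $T$. Add to the tilted variable an independent Gaussian of variance $1/s$. The sum $\varphi$ has density proportional to

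$$\exp\left(-\tfrac12s\varphi^2+W_T(s\varphi)\right). \tag{8}$$

Take $s=\ell-1$ and add a field $h\varphi$. Then $\langle\varphi\rangle_h=m_+(h)+h/s$, and integration by parts gives $m_+(h)=\langle m_T(s\varphi)\rangle_h$. The odd function $m_T(s\varphi)-\bar\theta s\varphi/\ell$ is at most $z=(B\ell)^{-1/2}\sum z_i$ for $\varphi\ge0$, so its expectation is at most $z$. Hence $m_+\le(\bar\theta/\ell)(sm_++h)+z$, which is the claim. ∎

## 3.2 An exact equation for the disorder cumulants

For variables $h_1,\dots,h_k$ put $q_{2j}=\sum_\alpha h_\alpha^{2j}$, so that $q_0=k$. Consider the formal power series

$$\mathcal W=\log\mathbb E\exp\sum_\alpha W(h_\alpha)=\log\mathbb E\exp\sum_{j\ge1}\frac{\kappa_{2j}\,q_{2j}}{(2j)!}.$$

Up to numerical factors, its coefficients are the joint disorder cumulants of the $\kappa_{2j}$. The *degree* of such a cumulant is the degree in $h$ of its term. By (6),

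$$\partial_se^{\mathcal W}=\tfrac12\nabla^2e^{\mathcal W}-k\,\partial_{q_2}e^{\mathcal W}.$$

On series in the $q_{2j}$, the Laplacian depends on $k$ only through the term $2k\,\partial_{q_2}$. This dependence cancels the last term. Therefore $\partial_s\mathcal W=\frac12(\nabla^2\mathcal W+|\nabla\mathcal W|^2)$, *provided that we set $q_0=0$*. We do so from now on. No analytic continuation is involved.

Let $\Gamma(\phi)=\frac12\mu q_2+\Gamma_4+\Gamma_6+\cdots$ be the formal Legendre transform of $\mathcal W$, where the $q_{2j}$ are now power sums of the $\phi_\alpha$. Then

$$\mu=\frac1{\mathbb Ea},\qquad\Gamma_4=\frac{uq_4-3\Delta q_2^2}{24},\qquad u=\mu^4\,\mathbb Eb,\qquad\Delta=\mu^4\operatorname{Var}a.$$

In general, $\Gamma_{2k}$ is a sum over trees. Each term is a power of $\mu$ times a product of cumulants of degrees $2k_i\ge4$, with $\sum(k_i-1)=k-1$. The inverse relation has the same form.

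The first part of a step replaces $\Gamma(\phi)$ by $B\,\Gamma((\ell/B)^{1/2}\phi)$. It multiplies $\mu$ by $\ell$ and $\Gamma_4$ by $e^\lambda$. It multiplies $\Gamma_6$ by $e^{2\lambda}/\ell$, and every $\Gamma_{2k}$ with $k\ge3$ by a factor at most $1/3$.

During the tilt, $\partial_s\Gamma=-\frac12q_2-\frac12\operatorname{tr}(\Gamma'')^{-1}$. Indeed, the identity $\nabla^2\mathcal W=\operatorname{tr}(\Gamma'')^{-1}$ holds for every number of variables. It is polynomial in $q_0$ in each degree, so it also holds at $q_0=0$. Separating degrees, we obtain

$$\partial_s\mu=-1+\frac{u/2-\Delta}{\mu^2}, \tag{9}$$

$$\partial_s\Gamma_{2k}=\frac{\nabla^2\Gamma_{2k+2}}{2\mu^2}-\sum_{j\ge2}\frac{(-1)^j}{2\mu^{j+1}}\sum\operatorname{tr}\left(\Gamma_{2k_1}''\cdots\Gamma_{2k_j}''\right)\qquad(k\ge2). \tag{10}$$

The inner sum is over $k_i\ge2$ with $\sum(k_i-1)=k$.

The matrix $\mathsf M=\Gamma_4''=\frac12\operatorname{diag}(u\phi_\alpha^2-\Delta q_2)-\Delta\phi\phi^{\mathsf T}$ has the traces

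$$\operatorname{tr}\mathsf M=(\tfrac12u-\Delta)q_2,\qquad\operatorname{tr}\mathsf M^2=(\tfrac14u^2-u\Delta)q_4+(2\Delta^2-\tfrac12u\Delta)q_2^2,$$

$$\operatorname{tr}\mathsf M^3=(\tfrac18u^3-\tfrac34u^2\Delta)q_6+(3u\Delta^2-\tfrac38u^2\Delta)q_4q_2+(\tfrac38u\Delta^2-\tfrac{13}4\Delta^3)q_2^3.$$

Since $\nabla^2q_6=30q_4$, $\nabla^2(q_4q_2)=16q_4+12q_2^2$ and $\nabla^2q_2^3=24q_2^2$, we have

$$\nabla^2\operatorname{tr}\mathsf M^3=(\tfrac{15}4u^3-\tfrac{57}2u^2\Delta+48u\Delta^2)q_4+(45u\Delta^2-\tfrac92u^2\Delta-78\Delta^3)q_2^2. \tag{11}$$

Writing $\nabla^2\Gamma_6=X_1q_4+X_2q_2^2$, the case $k=2$ of (10) reads

$$\partial_su=-\frac{3u(u-4\Delta)}{\mu^3}+\frac{12X_1}{\mu^2},\qquad\partial_s\Delta=-\frac{2\Delta(u-4\Delta)}{\mu^3}-\frac{4X_2}{\mu^2}. \tag{12}$$

# 4 Rare Regions.

We compare the couplings with the sequence

$$g_0=1/V,\qquad g_{n+1}^{-2}=e^{-2\lambda}g_n^{-2}+1.$$

It is non-increasing, and it satisfies $\lambda\le g_n^2$ and $g_{n+1}/g_n=1+O(g_n^2)$. Put $\delta_n=g_n^{9/20}$ and $\theta_n=1-g_n^{1/5}$. We drop the index $n$ when it is clear.

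For a block of level $n$ define

$$Z=\sup_{h\ge0}\left(m(h)-\tfrac32h\right),\qquad Y=\sup_{h\ge0}\left(m(h)-\theta_nh\right),\qquad E=\max\left(|a-1|,\sqrt b\right),$$

$$d=\max\left\{\min(E,3),\ 4(16Z)^{1/20}\right\},\qquad\Lambda=\max\left\{1,\ d/\delta_n,\ g_n^{1/2}Y\right\}.$$

Here $E$ measures the distance from the Gaussian fixed point, $Z$ measures the moment of an ordered block, and $Y$ controls large fields. Note that $0\le Z\le Y$.

If $a\le2$, then $E\le2\sqrt2$, so $E\le d$. If $a>2$, then (5) gives $\sqrt a\le16Z$, so $d>4$ and $a\le(d/4)^{40}$. In both cases

$$E\le\delta\Lambda^{40}. \tag{13}$$

Let $\Lambda_{(1)}\ge\Lambda_{(2)}$ be the two largest values of $\Lambda$ among the children of a block. The next lemma says that the effect of one exceptional child decays, however exceptional that child is.

**Lemma 2.** *There is $\nu<1$ such that, for every $\beta$ and every realization of the disorder,*

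$$\Lambda_+\le\nu\Lambda_{(1)}+C\Lambda_{(2)}^{22/19}. \tag{14}$$

*Proof.* We use the bounds $B\ge16$, $e^\lambda\le1.02$, $\ell/B\le0.26$ and $(\ell-1)/B\le0.19$. Lemma 1(b) with $\theta_i=\theta_n$ gives $Y_+\le0.51\sum Y_i$. It remains to bound $d_+$.

Let child $1$ have the largest $\Lambda$, and put $d_*=\max_{i\ge2}d_i\le\delta\Lambda_{(2)}$. Let $d_0$ be a small constant.

Suppose first that $d_*\le d_0$. Then $m_i(h)\le(1+d_*)h$ for $i\ge2$, while $m_1(h)\le\frac32h+Z_1$. In Lemma 1(b) the denominator is at least $0.9$ and the resulting slope is below $3/2$. Hence $Z_+\le\frac34Z_1$.

If $a_1>2$, then $\min(E_+,3)\le\frac34d_1$, because $d_1>4$. If $a_1\le2$, then $x=(\ell-1)(\bar a-1)$ satisfies $|x|\le0.2$, and Lemma 1(a) gives

$$|a_+-1|\le\frac{\ell|\bar a-1|}{1-x}+\frac{e^\lambda\bar b}{2\bar a(1-x)^3}\le(0.33+0.2)E_1+Cd_*,$$

$$\sqrt{b_+}\le\frac{(e^\lambda\bar b)^{1/2}}{(1-x)^2}\le0.4E_1+Cd_*.$$

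In either case $d_+\le(3/4)^{1/20}d_1+Cd_*$.

Suppose now that $d_*>d_0$. Then $\delta^{-1}\le C\Lambda_{(2)}$, and so $g^{-1/2}\le C\Lambda_{(2)}^2$. Thus $Z_+\le Y_+\le C\Lambda_{(2)}^2\Lambda_{(1)}$. By Young's inequality,

$$d_+/\delta\le C\Lambda_{(2)}^{11/10}\Lambda_{(1)}^{1/20}\le\tfrac12\Lambda_{(1)}+C\Lambda_{(2)}^{22/19}.$$

Since $\delta_{n+1}/\delta_n$ is close to one, (14) follows. ∎

We also have, for all $s\in[0,\ell-1]$,

$$\left|a(s)-(\ell-s)^{-1}\right|+\sqrt{b(s)}\le C\delta\Lambda_{(1)}^{81}. \tag{15}$$

Indeed, if all the $d_i$ are at most $d_0$, Lemma 1(a) bounds the left side by $C\max d_i$. Otherwise $1\le C\delta\Lambda_{(1)}$, and by (13) and (14) the left side is at most $C(1+a_+)\le C\Lambda_{(1)}^{80}$.

# 5 The Flow of the Couplings.

Call $\beta$ *$n$-admissible* if $|\mu_k-1|\le\delta_k$ for all $k\le n$. Put

$$\rho=u/\Delta,\qquad I=\Delta^3/u^2,\qquad\Psi(x)=e^{-(\log x)^3}.$$

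**Proposition 3.** *There are constants $x_0,c_1,C_1$ such that, for $V$ large and $\beta$ $n$-admissible:*

*(i) $\mathbb P(\Lambda_n>x)\le\Psi(x)$ for $x\ge x_0$.*

*(ii) $c_1g_n\le u_n,\Delta_n\le C_1g_n$.*

*(iii) At level $n$, and throughout the next step, the cumulants of degree $2k\ge4$ are $O(g_n^{k-1})$.*

*(iv) The couplings obey*

$$\mu_{n+1}-1=\ell(\mu_n-1)+O(g_n), \tag{16}$$

$$\log\frac{\rho_{n+1}}{\rho_n}=-\frac\tau2\Delta_n(\rho_n-4)+O(g_n\delta_n+2^{-n}g_n), \tag{17}$$

$$\log\frac{I_{n+1}}{I_n}=\lambda-\frac32\tau\omega\left(u_n^2-4u_n\Delta_n+6\Delta_n^2\right)+O(g_n^2\delta_n+2^{-n}g_n). \tag{18}$$

*Proof.* We assume (i) and (ii) up to level $n$. We deduce (iii) and (iv), and then (ii) and (i) at level $n+1$. The constants $x_0,c_1,C_1$ are fixed first and $V$ is chosen last.

*Level zero.* Here $W=\sum_x\xi_x\log\cosh(h\sqrt{\beta/V})$, so

$$\mu_0=\frac1{\beta p},\qquad u_0=\frac2{\beta^2p^3V},\qquad\rho_0=\frac2{1-p},\qquad\Gamma_{2k}=O(V^{1-k}).$$

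We always have $Y\le\sqrt{\beta V}$, and hence $\Lambda_0\le CV^{1/2}$. By Hoeffding's inequality, $|a-1|\le3\delta_0$ outside an event of probability at most $2\exp(-V^{1/10}/C)$. Outside that event $\Lambda_0\le x_0:=3+\sqrt{2/p}$. This proves (i) at level zero.

*Higher vertices.* By (i), all moments of $\Lambda$ are bounded. So (15) gives $\mu(s)=\ell-s+O(\delta)$. It also shows that the cumulants of degree $2k\ge4$ are $O(\delta^k)$, and hence $\Gamma_{2k}=O(\delta^k)$. By (10), $\partial_s\Gamma_4=O(\delta^3)=o(g)$. Thus $u$ and $\Delta$ remain of order $g$ during each step, and (9) gives (16).

We now improve the bounds for $k\ge3$. Suppose that, for some $j\ge0$,

$$\Gamma_{2k}=O(g^{e_k})\quad\text{for all }k\ge2,\qquad e_k=\min\left\{k-1,\tfrac9{20}(k+j)\right\}.$$

We have just seen that this holds for $j=0$. Since $\sum(k_i-1)=k$ in (10), its right side is $O(g^{f})$ with $f=\min\{k,\frac9{20}(k+j+1)\}$. For $k\ge3$ the rescaling contracts by $1/3$, so $\Gamma_{2k}=O(g^f+2^{-n}g^{k-1})$. This gives the hypothesis for $j+1$. After finitely many iterations,

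$$\Gamma_{2k}=O(g^k+2^{-n}g^{k-1})\qquad(k\ge3). \tag{19}$$

Inverting the Legendre transform proves (iii).

*The sextic vertex.* By (10) and (19), $\Gamma_4$ changes by $O(g^2)$ in one step. With $\mathsf M_n$ taken at level $n$, it follows that

$$\partial_s\Gamma_6=\frac{\operatorname{tr}\mathsf M_n^3}{2(\ell-s)^4}+O(g^3\delta+2^{-n}g^3).$$

The function $F(s)=\frac16[(\ell-s)^{-3}+\ell^{-1}+\ell^{-2}]$ satisfies $F'(s)=\frac12(\ell-s)^{-4}$ and $F(0)=F(\ell-1)/\ell$. So at each step the difference $\Gamma_6-F\operatorname{tr}\mathsf M_n^3$ contracts by $1/3$, up to the error just displayed. Therefore

$$\Gamma_6(s)=F(s)\operatorname{tr}\mathsf M_n^3+O(g^3\delta+2^{-n}g^2). \tag{20}$$

*The quartic vertices.* Equation (17) follows from (12), (19) and $\int_0^{\ell-1}\mu^{-3}ds=\tau/2+O(\delta)$.

In $\partial_s\log I$ the first terms of (12) cancel exactly. By (11) and (20), what remains is

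$$\partial_s\log I=-\frac{12}{\mu^2}\left(\frac{X_2}\Delta+\frac{2X_1}u\right)=-\frac{36F(s)}{(\ell-s)^2}\left(u_n^2-4u_n\Delta_n+6\Delta_n^2\right)+O(g^2\delta+2^{-n}g).$$

Since $\int_0^{\ell-1}F(s)(\ell-s)^{-2}ds=\tau\omega/24$ and the rescaling multiplies $I$ by $e^\lambda$, we obtain (18).

For $V$ large, the drift in (17) dominates the error $O(g\delta)$ whenever $|\rho-4|\ge1$, and it points towards $4$. The other errors sum to $O(1/V)$. Hence $1\le\rho_k\le\rho_0+4$ for $k\le n+1$. As $\Delta=I\rho^2$, equation (18) becomes

$$I_{n+1}^{-2}=e^{-2\lambda}I_n^{-2}+3\tau\omega\rho_n^4\left[(\rho_n-2)^2+2\right]+O(\delta_n+2^{-n}/g_n). \tag{21}$$

The middle term lies between positive constants that depend only on $L$ and $p$. The errors $2^{-k}/g_k$ sum to $O(V)$, which is small compared with $g_{n+1}^{-2}\ge V^2$. Comparing (21) with the recursion for $g_n^{-2}$ proves (ii) at level $n+1$, with constants that depend only on $L$ and $p$.

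*Tails.* Let $\beta$ be $(n+1)$-admissible. By (iii), at level $n+1$ we have $\operatorname{Var}a=O(g)$, $\operatorname{Var}b=O(g^3)$ and $\mathbb Ec=O(g^2)$. So with probability $1-O(g^{1/20})$,

$$|a-1|\le3\delta,\qquad g/C\le b\le Cg,\qquad c\le g^{39/20}.$$

On this event $Z=0$. At $h=g^{-9/20}$, inequality (4) gives $m(h)/h\le1-g^{1/10}/C\le\theta_{n+1}$. Since $m(h)/h$ decreases, it follows that $Y\le2g^{-9/20}$. Thus

$$\mathbb P(\Lambda_{n+1}>3)\le Cg^{1/20}. \tag{22}$$

Fix $\nu_1\in(\nu,1)$. By (14) and the independence of the children, for large $x$,

$$\mathbb P(\Lambda_{n+1}>x)\le B\,\Psi(x/\nu_1)+B^2\,\Psi\!\left((x/C)^{19/22}\right)^2.$$

Because $2(19/22)^3>1$, the right side is at most $\Psi(x)$ for all $x\ge x_1$, where $x_1$ does not depend on $V$. For $x_0\le x\le x_1$ we use (22) and take $V$ large. This proves (i) at level $n+1$. ∎

By (17), $y_n=|\log(\rho_n/4)|$ satisfies $y_{n+1}\le(1-g_n/C)y_n+C(g_n\delta_n+2^{-n})$. Since $\sum g_n=\infty$, it follows that

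$$\rho_n=4+O(\delta_n)\qquad\text{for }n\ge n_0(V,\epsilon), \tag{23}$$

uniformly over $n$-admissible $\beta$.

# 6 The Temperature Derivative.

A dot denotes $\beta\,\partial_\beta$. The renormalization step does not depend on $\beta$, which enters only at level zero.

**Lemma 4.** *Put $x=h^2/2$. At every level and every $s$, we have $(-1)^{j-1}\partial_x^j\dot W\ge0$ for all $j\ge1$.*

At $h=0$ this is an instance of the monotonicity of Ursell functions [19]. We need all real $h$, and we give an independent proof.

*Proof.* The function $f(x)=hm(h)=\sum_j4x/(\alpha_j^2+2x)$ has the stated sign pattern. At level zero $\dot W=f/2$. Sums and rescalings preserve the pattern. During the tilt, (6) shows that $v_j=\partial_x^j\dot W$ satisfies

$$\partial_sv_j=x\partial_x^2v_j+\left(j+\tfrac12+f\right)\partial_xv_j+jf'v_j+\sum_{i<j}\binom j{i-1}f^{(j-i+1)}v_i.$$

In the variable $h$, the first two terms are half the radial Laplacian in dimension $2j+1$, plus the drift $m\,\partial_h$. The block is finite, so $m$, $f'$ and $v_j$ are bounded. By induction on $j$, the last sum has sign $(-1)^{j-1}$. The maximum principle gives the claim. ∎

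In particular $\dot a,\dot b,\dot c\ge0$, $\dot\kappa_8\le0$, and $0\le\dot W'(h)\le\dot ah$ for $h\ge0$. Differentiating (7), we get

$$\partial_s\dot a=2a\dot a-\tfrac12\dot b,\qquad\partial_s\dot b=4a\dot b+4b\dot a-\tfrac12\dot c,\qquad\partial_s\dot c\le6a\dot c+6c\dot a+20b\dot b. \tag{24}$$

**Proposition 5.** *For $n$-admissible $\beta$, we have $\dot\mu_n<0$ and*

$$\log\frac{\dot\mu_{n+1}}{\dot\mu_n}=\log\ell-\tau\left(\frac{u_n}2-\Delta_n\right)+O\!\left(g_n^{6/5}+(2/3)^n\right). \tag{25}$$

*Proof. A bound for all realizations.* Let $N=\dot a+\dot b+\dot c$. The function $\frac12\dot a(0)s^2\varphi^2-\dot W_T(s\varphi)$ increases with $|\varphi|$. So, in the measure (8),

$$\dot a(s)=\operatorname{Cov}\left(\varphi^2,\dot W_T(s\varphi)\right)\le\tfrac12s^2\dot a(0)\operatorname{Var}\varphi^2\le(1+sa(s))^2\dot a(0).$$

The first equation of (24) now bounds $\int\dot b\,ds$. The second then bounds $\dot b(s)$ and $\int\dot c\,ds$, and the third bounds $\dot c(s)$. With (13) and (14), this gives

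$$N(s)\le C(1+a_+)^5\sum_iN_i\le C\Lambda_{(1)}^{400}\sum_iN_i. \tag{26}$$

*A weighted norm.* Choose $K$ with $2K\log(1/\nu_1)\ge401$, and put $w(x)=e^{K(\log x)^2}$. Let $\mathcal N_n=\|N_nw(\Lambda_n)\|$, where $\|\cdot\|$ is the $L^2(\mathbb P)$ norm.

For each child $i$, (14) gives $\Lambda_+\le\nu\Lambda_i+\Xi_i$, with $\Xi_i=C\max_{j\ne i}\Lambda_j^2$. The variable $\Xi_i$ is independent of child $i$. If $\Xi_i\le(\nu_1-\nu)\Lambda_i$, then

$$\Lambda_{(1)}^{400}w(\Lambda_+)\le\Lambda_i^{400}w(\nu_1\Lambda_i)\le Cw(\Lambda_i)/\Lambda_i.$$

Otherwise the left side is at most $(C\Xi_i)^{400}w(C\Xi_i)$, whose norm is bounded by Proposition 3(i). For any $\eta_0>0$ we have $w(x)/x\le\eta_0w(x)+C(\eta_0)$. Taking $\eta_0$ small, we deduce from (26) that

$$\mathcal N_{n+1}\le\mathcal N_n+C\|N_n\|. \tag{27}$$

*Typical blocks.* Put $\eta=g^{2/5}$ and $\mathcal G=\{\Lambda_{(1)}\le g^{-1/20}\}$. The indicator of $\mathcal G^c$ is at most $g^2\Lambda_{(1)}^{40}$. By (26) and independence, $\|N(s)1_{\mathcal G^c}\|\le Cg^2\mathcal N_n$.

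On $\mathcal G$ all the $d_i$ are at most $\eta$. By Lemma 1(a), $a(s)=(\ell-s)^{-1}+O(\eta)$, $b(s)=O(\eta^2)$ and $c(s)=O(\eta^3)$. With $G=\ell/(\ell-s)$, integration of (24) gives

$$\dot a(s)=G^2\dot a(0)+O\left(\eta\dot a(0)+\dot b(0)\right),\qquad\dot b(s)\le(1+C\eta)G^4\dot b(0)+C\eta^2\dot a(0),$$

$$\dot c(s)\le(1+C\eta)G^6\dot c(0)+C\eta^2\dot b(0)+C\eta^3\dot a(0).$$

Let $D_n=\mathbb E\dot a_n$. Averaging over $B$ independent children divides a standard deviation by $\sqrt B$, and $\ell/\sqrt B\le2$. With $R_n=\eta\|\dot a_n\|+\|\dot b_n\|+g^2\mathcal N_n$, we obtain

$$|D_{n+1}-\ell D_n|\le CR_n,\qquad\|\dot a_{n+1}-D_{n+1}\|\le2\|\dot a_n-D_n\|+CR_n,$$

$$\|\dot b_{n+1}\|\le2\|\dot b_n\|+C\left(\eta^2\|\dot a_n\|+g^2\mathcal N_n\right),$$

$$\|\dot c_{n+1}\|\le\|\dot c_n\|+C\left(\eta^2\|\dot b_n\|+\eta^3\|\dot a_n\|+g^2\mathcal N_n\right).$$

At level zero $(\dot a,\dot b,\dot c)=(a,2b,3c)$. Since $\ell\ge4$, these inequalities and (27) give by induction $D_{n+1}\ge3D_n$, $\mathcal N_n\le CD_n$, and

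$$\|\dot a-\mathbb E\dot a\|\le C\eta D_n,\qquad\|\dot b\|\le C\eta^2D_n,\qquad\|\dot c\|\le C\eta^3D_n. \tag{28}$$

The same estimates show that (28) holds for every $s$ in the step, and that $-\dot\mu(s)=\mu^2\,\mathbb E\dot a(s)$ is comparable to $D_n$.

*The growth rate.* By (15) and (28), the dot derivatives of the cumulants of degrees $4$ and $6$ are $O(\eta^2D_n)$ and $O(\eta^3D_n)$ respectively. Hence $\dot\Gamma_4=O(\eta^2D_n)$ and $\dot\Gamma_6=O(\eta^3D_n)$. Differentiating (12) then gives $\partial_s\dot\Gamma_4=O(\eta^3D_n)$.

The rescaling multiplies $\dot\Gamma_4$ by at most $2$, while $D_n$ grows by a factor at least $3$. Therefore $\dot\Gamma_4=O\left((\eta^3+(2/3)^n)D_n\right)$. Finally, (9) gives

$$\partial_s\dot\mu=-\frac{u-2\Delta}{\mu^3}\dot\mu+\frac{\dot u/2-\dot\Delta}{\mu^2}.$$

Dividing by $\dot\mu$ and integrating in $s$ proves (25). ∎

# 7 The Critical Point.

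Each $\mu_n$ is a continuous decreasing function of $\beta$. By (16) and induction, the $n$-admissible values of $\beta$ form nested closed intervals, and on the $n$-th interval $\mu_n$ runs through all of $[1-\delta_n,1+\delta_n]$. Since $D_n\ge3^nD_0$, the intervals shrink to a point $\beta_*$. Let $\beta_n$ be the left endpoint of the $n$-th interval, so that $\mu_n(\beta_n)=1+\delta_n$.

**Lemma 6.** $\ \ell^n/C\le\chi(\beta_n)\le C\ell^n/\delta_n$.

*Proof.* The lower bound follows from monotonicity in the volume. For the upper bound we must follow the rare regions into the high temperature phase.

Write $\delta=\delta_n$ and $\eta_k=\frac\delta2(\frac9{10})^k$, and define slopes by

$$\vartheta_0=\frac1{1+\delta/2},\qquad\tilde\vartheta_k=\frac{\vartheta_k}{\ell-(\ell-1)\vartheta_k},\qquad\vartheta_{k+1}=(1+\eta_k)\tilde\vartheta_k.$$

The numbers $y_k=1/\vartheta_k-1$ obey $y_{k+1}=(\ell y_k-\eta_k)/(1+\eta_k)$. Hence they increase, and $y_k\ge\delta\ell^k/C$. For a block of level $n+k$ put

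$$\zeta_k=\vartheta_k^{-1/2}\sup_{h\ge0}\left(m(h)-\vartheta_kh\right),\qquad\pi_k=\mathbb P(\zeta_k>0).$$

By Proposition 3(iii), $\mathbb E(a_n-\mathbb Ea_n)^{2j}=O(g^j)$ for each $j$. Hence $\pi_0\le\mathbb P(a_n>\vartheta_0)$ is smaller than any fixed power of $g=g_n$. So is each moment of $\zeta_0$, because $\zeta_0\le2Y\le2g^{-1/2}\Lambda_n$.

Let $X$ be $0.51$ times the sum of $\zeta_k$ over the children of a block. Lemma 1(b) gives $m_+(h)\le\tilde\vartheta_kh+X\tilde\vartheta_k^{1/2}$. Thus $\zeta_{k+1}\le X$. Moreover, by (5), $\zeta_{k+1}=0$ unless $X\ge\eta_k^{3/2}/4$.

Choose $R\ge2$ with $B(3/4)^R\le\frac12(4/5)^R$. If $\zeta_{(1)}\ge\zeta_{(2)}$ are the two largest values among the children, then $X^R\le(3/4)^R\zeta_{(1)}^R+C\zeta_{(2)}^R$. By independence,

$$\mathbb E\zeta_{k+1}^R\le\mathbb EX^R\le\left[\tfrac12(4/5)^R+C\pi_k\right]\mathbb E\zeta_k^R,\qquad\pi_{k+1}\le C\eta_k^{-3R/2}\,\mathbb EX^R.$$

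Since $4/5<(9/10)^{3/2}$, induction gives

$$\mathbb E\zeta_k^R\le(4/5)^{Rk}\,\mathbb E\zeta_0^R,\qquad\pi_{k+1}\le C\delta^{-3R/2}\,\mathbb E\zeta_0^R.$$

The last quantity is small enough to continue the induction. By (5), $a_{n+k}\le C\vartheta_k(1+\zeta_k^2)$. Therefore $\mathbb Ea_{n+k}\le C\ell^{-k}/\delta$, as required. ∎

At $\beta_*$ we have $\mathbb Ea_n\ge1/2$ for all $n$, so $\chi(\beta_*)=\infty$. Lemma 6 then shows that $\beta_c=\beta_*$.

Equation (16) gives $|\mu_n(\beta_c)-1|\le\delta_n/3$. By the mean value theorem, the reduced temperature $t_n$ corresponding to $\beta_n$ satisfies

$$\log(1/t_n)=\log|\dot\mu_n(\beta)|+O(\log1/\delta_n) \tag{29}$$

for some $n$-admissible $\beta$.

# 8 Results in Four Dimensions.

Define

$$A=\left(\frac{L^4-1}{9\,(L^4+4L^2+1)\log L}\right)^{1/2}.$$

**Theorem 1.** *Let $\epsilon=0$, $L\ge2$ and $0<p<1$, and let $r\ge r_0(L,p)$. Then $0<\beta_c<\infty$ and, as $t\downarrow0$,*

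$$\chi=t^{-1}\exp\left[A\sqrt{|\log t|}+O\left(|\log t|^{2/5}\right)\right]. \tag{30}$$

*At $\beta_c$, the thermal law of the block spin $S_n$ converges in probability to the standard Gaussian law. Moreover, for the magnetization $M$ of a block of level $n$,*

$$\sqrt{18\tau\omega n}\ \frac{\operatorname{Var}\langle M^2\rangle}{(\mathbb E\langle M^2\rangle)^2}\to1,\qquad\sqrt{18\tau\omega n}\ \frac12\left(3-\frac{\langle M^4\rangle}{\langle M^2\rangle^2}\right)\to2,$$

*where the second limit holds in probability.*

*Proof.* Constants may now depend on $r$. We have $g_n=(V^2+n)^{-1/2}$. Insert (23) into (21) and use $\Delta=I\rho^2$. This gives

$$\Delta_n=(18\tau\omega n)^{-1/2}\left(1+O(n^{-9/40})\right),\qquad u_n=4\Delta_n\left(1+O(n^{-9/40})\right), \tag{31}$$

uniformly over $n$-admissible $\beta$. Summing (25) and using (29), we find

$$\log(1/t_n)=n\log\ell-\sqrt{\frac{2\tau n}{9\omega}}+O(n^{2/5}).$$

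For $\beta_n\le\beta\le\beta_{n+1}$, Lemma 6 and monotonicity give $\log\chi=n\log\ell+O(\log n)$. Hence

$$\log(t\chi)=\sqrt{\frac{2\tau n}{9\omega}}+O(n^{2/5}),\qquad n=\frac{|\log t|}{2\log L}+O(\sqrt n).$$

This is (30), since $A^2=\tau/(9\omega\log L)$.

At $\beta_c$ we have $a_n\to1$ and $b_n\to0$ in probability. By (4), $W(h)\to h^2/2$ in probability, which gives the Gaussian limit. The two ratios in the theorem are $\Delta_n/\mu_n^2$ and $b_n/(2a_n^2)$. Their limits follow from (31) and $\operatorname{Var}b_n=O(g_n^3)$. ∎

Thus $t\chi$ grows faster than every power of $|\log t|$. In this model the correction $|\log t|^{1/3}$ of the pure system, which was used in [1] to fit the data at $p=0.8$, is wrong at every dilution. Nevertheless $\gamma=1$, and the constant $A$ is the same for weak and for strong dilution.

The apparent exponent $\log\chi/|\log t|$ exceeds one by about $A/\sqrt{|\log t|}$. So a Gaussian fixed point can produce a long-lasting excess of $\gamma$, of the same sign as the one measured in [1]. For $L=2$ we have $A\approx0.27$, to be compared with the value $\sqrt{6/53}\approx0.34$ predicted on $\mathbb Z^4$.

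# 9 Results in $4-\epsilon$ Dimensions.

**Theorem 2.** *Let $L\ge2$, $0<p<1$ and $r\ge r_0(L,p)$. For all sufficiently small $\epsilon>0$, the lower and upper limits of $\log\chi/|\log t|$ as $t\downarrow0$ are both*

$$1+\tfrac12A\sqrt\epsilon+O(\epsilon^{3/5}).$$

*At $\beta_c$, the relative variance of $\langle M^2\rangle$ stays bounded away from zero as the block grows, and so does the averaged fourth cumulant $\mathbb Eb_n$.*

*Proof.* Now $g_n$ tends to a limit of order $\sqrt\lambda$. For large $n$, equations (21) and (23) give

$$\Delta_n=\sqrt{\frac\lambda{9\tau\omega}}\left(1+O(\lambda^{9/40})\right),\qquad u_n=4\Delta_n\left(1+O(\lambda^{9/40})\right).$$

This proves the last assertion. By (25), (29) and Lemma 6, as $n\to\infty$,

$$\frac{\log(1/t_n)}n=\log\ell-\sqrt{\frac{\tau\lambda}{9\omega}}+O(\lambda^{3/5})+o(1),\qquad\frac{\log\chi(\beta_n)}n\to\log\ell.$$

Monotonicity in $\beta$ covers the temperatures between $\beta_n$ and $\beta_{n+1}$. It remains to insert $\lambda=\epsilon\log L+O(\epsilon^2)$ and $\log\ell=2\log L+O(\epsilon)$. ∎

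In the pure hierarchical model $\gamma-1$ is of order $\epsilon$ [11]. Dilution therefore does produce new, non-Gaussian critical behavior just below four dimensions, and this behavior merges with the Gaussian one at $\epsilon=0$. The same constant $A$ appears in both theorems, just as $\sqrt{6/53}$ appears in both (1) and (2).

Several questions remain open. The power of $|\log t|$ that multiplies (30), on which the published predictions for $\mathbb Z^4$ disagree [7], lies inside our error term. Because we require large cells, we do not exclude a further fixed point that attracts only strongly coupled models. Finally, (1) remains unproved on $\mathbb Z^4$.
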